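\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
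\newcommand{\YY}{\mathcal Y}
\newcommand{\DD}{\mathsf D}
\newcommand{\M}{\overline M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\half}{\tfrac12}
\newcommand{\sHom}{\mathcal H\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Invariant strong exceptional collections]{Invariant strong exceptional collections on moduli spaces of pointed rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n$, the moduli space $\M_{0,n}$ has a full strong exceptional collection of vector bundles which is permuted by the symmetric group $S_n$. This answers the strong form of a question of Orlov. Without strongness, the answer is due to Castravet and Tevelev. The proof rests on a general criterion, which removes the $\Ext^1$ groups from an invariant exceptional collection by a long sequence of levelled mutations, and on the fact that the hypotheses of this criterion survive blowing up an orbit of transversal centres.
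\end{abstract}

\thanks{2020 {\em Mathematics Subject Classification.} 14F08, 14H10, 16G20}
\thanks{{\em Key words and phrases.} Strong exceptional collection, tilting bundle, levelled mutation, moduli of stable curves, Hassett space}
\maketitle
\tableofcontents

\section{Introduction}

A full exceptional collection cuts the derived category of a variety into copies of the derived category of a point. If the collection is strong, it also describes how these copies are glued: the category is then the derived category of an acyclic quiver with relations \cite{Bon89}. Strong collections are much harder to find. For instance, Orlov's formula \cite{Orl92} produces exceptional collections on blow-ups, but these are usually not strong.

The moduli space $\M_{0,n}$ of stable $n$-pointed rational curves is an iterated blow-up of $\PP^{n-3}$, so it has full exceptional collections \cite{MS12}. This presentation hides the action of the symmetric group. The following question is attributed to Orlov, and a positive answer is recorded as a conjecture in \cite[Section 2]{MS18}.

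\begin{question*}
Does $\M_{0,n}$ have a full strong exceptional collection whose objects are permuted by $S_n$?
\end{question*}

There are partial answers of two kinds. Castravet and Tevelev \cite{CT20a,CT20b,CT20c} constructed an $S_n$-invariant full exceptional collection for every $n$. It is assembled from many pieces supported on the boundary, and the construction does not control the higher extensions between them. Bakhtary \cite{Bak26} recently constructed a tilting bundle on $\M_{0,n}$, by extending the work of Hille and Perling on surfaces \cite{HP14} to arbitrary smooth blow-ups. Here the higher extensions vanish, but the construction breaks the symmetry and the summands need not be exceptional. Strong collections are also known on some contractions of $\M_{0,n}$, namely certain GIT quotients \cite{BDM22,CT20b,CT20c} and the Losev--Manin spaces \cite{San23}. We answer the question in full.

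\begin{thma}
For every $n\geq 3$, the space $\M_{0,n}$ has an $S_n$-invariant full strong exceptional collection consisting of vector bundles.
\end{thma}

The same holds for every genus zero Hassett space with a marking of weight one, see Theorem \ref{thm:hassett}. Our bundles have very large rank, and we do not describe them in closed form.

The strategy is to look first for a collection in which $\Ext^1$ is allowed. One could remove these groups by universal extensions as in \cite{HP14}, but this creates endomorphisms. We use mutations instead. A \emph{level} is a set of mutually orthogonal exceptional objects.

\begin{thmb}
Let a finite group $G$ act on a smooth projective variety $X$. Let $(\E_0,\ldots,\E_t)$, with $t\ge1$, be a full exceptional collection divided into $G$-invariant levels. Suppose that
\begin{enumerate}
\item its objects are sheaves of homological dimension at most one, and $\Ext^{\geq 2}$ vanishes between them;
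\item $\E_0$ and $\E_1$ consist of vector bundles with no $\Ext^1$ to any object of the collection, and $\dim\Hom(U,N)\geq \rk N+2$ for all $U\in\E_0$ and $N\in\E_1$;
\item for $i\geq1$, every object of $\E_i$ is a quotient of a sheaf in $\langle\E_0,\ldots,\E_{i-1}\rangle$.
\end{enumerate}
Then $X$ has a $G$-invariant full strong exceptional collection of vector bundles.
\end{thmb}

The first two levels span a wild bipartite quiver, so mutating them repeatedly gives bundles of unbounded rank. Once these are large enough, the next level can be mutated through them, and this produces a new wild pair. This is carried out in Section \ref{sec:strong}.

To apply Theorem B, we pass through Hassett spaces, following the inductive scheme of \cite{BM13,CT20c}. Symmetry forces us to blow up intersecting centres simultaneously, which creates $\Ext^{\ge2}$. Section \ref{sec:blowup} removes these groups. Section \ref{sec:quotients} treats the spaces at the bottom of the induction, and Section \ref{sec:hassett} completes the proof.

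\subsection*{Notation}
We work over $\C$, and $G$ is a finite group. We write $\DD(X)$ for the bounded derived category of coherent sheaves and $\Hom^\bullet(A,B)=\bigoplus_i\Hom(A,B[i])$. For a set $\Omega$ of objects, $\langle\Omega\rangle$ is the thick subcategory it generates and $\add\Omega$ consists of the summands of finite direct sums of its elements.

\section{Preliminaries}

\subsection{Levelled exceptional collections and mutations}
An object $E$ is \emph{exceptional} if $\Hom^\bullet(E,E)=\C$. An \emph{exceptional collection} is a sequence of non-empty levels $(\E_0,\ldots,\E_t)$ with $\Hom^\bullet(\E_j,\E_i)=0$ for $j>i$. It is \emph{full} if it generates $\DD(X)$, and \emph{strong} if all morphisms between its objects have degree zero. We call it \emph{semistrong} if it consists of sheaves and $\Ext^{\geq2}$ vanishes between them. It is \emph{invariant} if $G$ permutes the isomorphism classes in each level. Any exceptional collection permuted by $G$ can be arranged in this form, by grouping its objects according to the longest chain of non-zero $\Hom^\bullet$ spaces ending at them.

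Let $\N$ be a level and suppose that $\Hom^\bullet(F,\N)=0$. The \emph{left mutation} $LF$ is defined by the triangle
\[
 LF\to\bigoplus_{N\in\N}N\otimes\Hom^\bullet(N,F)\to F .
\]
The functor $L$ is an equivalence ${}^\perp\N\to\N^\perp$, whose inverse is the \emph{right mutation}. Replacing consecutive terms $(\N,\F)$ by $(L\F,\N)$ gives an exceptional collection generating the same subcategory, and $\Hom^\bullet(LF,N)=\Hom^\bullet(N,F)^*$ for $N\in\N$. See \cite{Bon89,Hil95}. Mutations through invariant levels preserve invariance.

\subsection{Relative notions}
Let $\pi:X\to Y$ be an equivariant morphism of smooth projective varieties. The word \emph{locally} will mean over the members of an affine open cover of $Y$. Put $H(A,B):=R\pi_*R\sHom(A,B)$, with cohomology sheaves $H^i(A,B)$. Fix an ample line bundle $\LL$ on $Y$ with invariant class. A thick subcategory of $\DD(X)$ is \emph{linear} if it is stable under tensoring with $\LL^{\pm1}$. For $\nu\gg0$, the sheaves $H^i(A,B)\otimes\LL^\nu$ are globally generated and
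\begin{equation}\label{eq:serre}
 \Ext^i(A,B\otimes\LL^\nu)=\Gamma(Y,H^i(A,B)\otimes\LL^\nu).
\end{equation}
Consider a semiorthogonal decomposition into linear subcategories, each generated by an invariant exceptional collection. By twisting these collections with rapidly increasing powers of $\LL$, we can arrange that $\Ext^i(A,B)=0$ whenever $A$ and $B$ belong to different components and $H^i(A,B)=0$. We call this \emph{spreading} the collections.

\begin{lemma}\label{lem:schanuel}
Let $S$ be a sheaf and let $\mathcal K\supset\add S$ be a class of sheaves closed under sums and summands. Suppose that $W\oplus W'$ has a surjective right $\add S$-approximation with kernel in $\mathcal K$. Then every right $\add S$-approximation of $W$ is surjective with kernel in $\mathcal K$.
\end{lemma}

\begin{proof}
Let $C\to W\oplus W'$ be the given map, with kernel $K$, and let $A\to W$ be an approximation. The direct sum $A\oplus C\to W\oplus W'$ of $A\to W$ and $C\to W'$ is also an approximation. Each of the two approximations of $W\oplus W'$ factors through the other. So the second is surjective, and its kernel $K'$ satisfies $K'\oplus C\cong K\oplus A\oplus C$, both being the fibre product.
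\end{proof}

\subsection{Hassett spaces}
Let $\ba=(a_1,\ldots,a_n)$ be rational weights in $(0,1]$ with sum greater than $2$, and put $a_S=\sum_{i\in S}a_i$. The Hassett space $\M_\ba$ parametrises weighted stable rational curves, on which the markings in $S$ may coincide if and only if $a_S\leq1$ \cite{Has03}. It is smooth and projective of dimension $n-3$ and depends only on the family of such sets $S$. Let $\Delta_S$ be the locus where these markings coincide. We use the following facts, for which we refer to \cite[Sections 4 and 8]{Has03}, \cite{KM11} and \cite{CT20b,CT20c}.
\begin{enumerate}[(H1)]
\item For disjoint sets $S_i$ with $a_{S_i}\le1$, the loci $\Delta_{S_i}$ meet transversally in the Hassett space obtained by replacing each $S_i$ with one marking of weight $a_{S_i}$. The normal bundle of $\Delta_S$ is the sum of $|S|-1$ copies of a line bundle.
\item Increasing the weights slightly has the effect of blowing up those $\Delta_S$ for which $a_S$ passes from $1$ to a larger value. Note that two such loci are disjoint if the two sets overlap.
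\item Let $\bb$ be weights in $(0,1)$ with sum $2$, and let $\ba$ be slightly larger. Then $\M_\ba$ is the GIT quotient $(\PP^1)^n/\!/_\bb\SL_2$, blown up at the images of the strictly semistable points.
\end{enumerate}

Let $V_l$ be the representation of $\SL_2$ on binary forms of degree $l$. For $E\subset\{1,\ldots,p\}$, let $\OO(E)$ be the product of the line bundles $\OO(1)$ of the factors of $(\PP^1)^p$ indexed by $E$, and put $V_l(E)=V_l\otimes\OO(E)$.

\begin{theorem}[{\cite[Theorem 1.2]{CT20c}}]\label{thm:CT}
Let $p=2r+1$. The bundles $V_l(E)$ with $l+|E|$ even and $l+\min(|E|,p-|E|)\leq r-1$ form a full strong exceptional collection on the symmetric quotient $(\PP^1)^p/\!/\SL_2$. Its levels are given by increasing $|E|$.
\end{theorem}

\section{A strong collection from levelled mutations}\label{sec:strong}

We prove Theorem B in a relative form, which is needed in the next section.

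\begin{setting}\label{setting}
Let $\pi:X\to Y$ be as above and let $P$ be a vector bundle on $X$ with $H^{>0}(P,P)=0$. A sheaf is \emph{projective} if it lies locally in $\add P$. It is \emph{short} if it is locally a summand of the cokernel of an injective map in $\add P$. A morphism $A\to W$ from a complex to a short sheaf is a \emph{cover} if $H^0(P,A)\to H^0(P,W)$ is surjective. For a closed point $y\in Y$, put $\Phi_y=H^0(P,-)\otimes\C(y)$.
\end{setting}

By Lemma \ref{lem:schanuel}, a cover by a projective sheaf is surjective with projective kernel. It splits locally if $W$ is projective. In the \emph{absolute case} $\pi=\mathrm{id}$ and $P=\OO_X$, projective means locally free, short means of homological dimension at most one, and a cover is a map which is surjective on zeroth cohomology sheaves.

\begin{definition}
Let $(\N_1,\N_0)$ be a strong exceptional collection of projective sheaves with two levels, such that $k_{UN}:=\dim\Hom(U,N)\geq3$ for all $U\in\N_1$ and $N\in\N_0$. Let $\N_{i+1}$ be the left mutation of $\N_{i-1}$ through $\N_i$. We call $(\N_1,\N_0)$ a \emph{seed} if all these mutations are given by locally split exact sequences of projective sheaves
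\begin{equation}\label{eq:seed}
 0\to LQ\to\bigoplus_{N\in\N_i}N\otimes\Hom(N,Q)\to Q\to0,\qquad Q\in\N_{i-1},\ i\geq1 .
\end{equation}
\end{definition}

Any linear functor $\Phi$ to finite-dimensional vector spaces restricts to a representation of the bipartite quiver of $(\N_1,\N_0)$. We say that $\Phi$ is \emph{rich} if zero is its only quotient representation $\Psi$ satisfying
\begin{equation}\label{eq:rich}
 \dim\Psi(N)\geq(k_{UN}-1)\dim\Psi(U)\qquad\text{for all }U\in\N_1,\ N\in\N_0 .
\end{equation}

\begin{lemma}\label{lem:rich}
Let $(\N_1,\N_0)$ be a strong pair of levels of projective sheaves with all $k_{UN}\geq3$. Each of the following conditions implies that $\Phi$ is rich.
\begin{enumerate}[a)]
\item For all $U,N$, the cokernel of $\Phi(U)\to\Phi(N)\otimes\Hom(U,N)^*$ has dimension less than $k_{UN}$.
\item Each $\Phi(N)$ is spanned by the images of the spaces $\Phi(U)$, and $\dim\Phi(N)\leq k_{UN}-2$ for all $U,N$.
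\end{enumerate}
If all $\Phi_y$ are rich, then the pair is a seed. If, in addition, $\Hom(A,-)$ is rich for a sheaf $A$, then it is exact on all the sequences \eqref{eq:seed}.
\end{lemma}

\begin{proof}
Let $\Psi$ be a quotient satisfying \eqref{eq:rich}. Condition a) passes to $\Psi$. If $\Psi(N)\neq0$, it gives $\dim\Psi(U)>k_{UN}(\dim\Psi(N)-1)$, so $\dim\Psi(U)\geq\dim\Psi(N)$, which contradicts \eqref{eq:rich}. Thus all $\Psi(N)$ vanish and $\Psi=0$. Under condition b), the inequality forces all $\Psi(U)$ to vanish, and again $\Psi=0$.

If $\Phi$ is rich, then the maps $\bigoplus_U\Phi(U)\otimes\Hom(U,N)\to\Phi(N)$ are surjective, since their cokernels form a quotient satisfying \eqref{eq:rich}. Taking $\Phi=\Phi_y$ and using Nakayama's lemma, we obtain \eqref{eq:seed} for $i=1$. The functors $\Phi=\Phi_y$ and $\Phi=\Hom(A,-)$ are exact on these sequences. By induction, it remains to show that they are rich for $(\N_2,\N_1)$.

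Let $\Psi$ be a quotient of $\Phi$ on this pair with $\dim\Psi(U)\geq(k_{UN}-1)\dim\Psi(LN)$ for all $U,N$. Define $\Psi(N)$ as the cokernel of $\Psi(LN)\to\bigoplus_U\Psi(U)\otimes\Hom(U,N)$. This is the usual reflection functor, and it gives a quotient of $\Phi$ on $(\N_1,\N_0)$ with
\[
 \dim\Psi(N)\geq k_{UN}\dim\Psi(U)-\dim\Psi(LN)\geq(k_{UN}-1)\dim\Psi(U).
\]
Hence all $\Psi(U)$ vanish, and so do all $\Psi(LN)$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $T$ be the direct sum of a strong exceptional collection of projective sheaves. Let $W$ be a short sheaf with $\Ext^{>0}(T,W)=0$ which is covered by an object of $\langle T\rangle$. Then $T\otimes\Hom(T,W)\to W$ is a cover.
\end{lemma}

\begin{proof}
The given cover factors through the right projection of $W$ to $\langle T\rangle$. A projective resolution of the module $\Hom(T,W)$ represents this projection by a complex $T^\bullet$ in $\add T$ concentrated in degrees at most zero. Since $H^0(P,T^0)\to H^0(P,T^\bullet)$ is surjective, $T^0\to W$ is a cover.
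\end{proof}

\begin{definition}
An invariant semistrong collection $(\E_0,\ldots,\E_t)$ of short sheaves is \emph{prepared} if
\begin{enumerate}
\item $(\E_0,\E_1)$ is a seed, whose objects have no $\Ext^1$ to any object of the collection;
\item for $i\geq2$, every object of $\E_i$ is covered by an object of $\langle\E_0,\ldots,\E_{i-1}\rangle$.
\end{enumerate}
\end{definition}

By Lemma \ref{lem:rich}\,b), the collection in Theorem B is prepared in the absolute sense. So Theorem B is a special case of the next result.

\begin{theorem}\label{thm:strong}
Let $\E$ be a prepared collection. Then $\langle\E\rangle$ is generated by an invariant strong exceptional collection of projective sheaves. If $\langle\E\rangle$ is linear and contains $P$, we can arrange that $P$ lies locally in $\add\N$, where $\N$ is the last level.
\end{theorem}

\begin{proof}
By induction on $j\geq1$, we construct an invariant strong collection $(\F,\N_1,\N_0)$ of projective sheaves which generates $\langle\E_0,\ldots,\E_j\rangle$. Here $\F$ may consist of several levels. We require the following properties.
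\begin{enumerate}[(i)]
\item $(\N_1,\N_0)$ is a seed, and $\Hom(A,-)$ is exact on the sequences \eqref{eq:seed} for all $A\in\F$.
\item Every $A\in\F$ lies locally in $\add\N_0$.
\item If $W\in\E_{j'}$ with $j'>j$, then no object of the collection has higher $\Ext$ to $W$, and every map from $\F$ to $W$ factors through $\add\N_0$.
\end{enumerate}
For $j=1$ we take $\F=\varnothing$. Assume that such a collection is given for some $j<t$.

\emph{Step 1: Mutating the seed.} The sequences \eqref{eq:seed} show that each $(\F,\N_{i+1},\N_i)$ is strong and satisfies (i)--(iii). Let $W$ be as in (iii) and $i\geq1$. As $\Ext^1(\N_{i-1},W)=0$, every map from $\N_{i+1}$ to $W$ also factors through $\add\N_i$. For $W\in\E_{j+1}$, Lemma \ref{lem:cover} therefore gives an exact sequence
\begin{equation}\label{eq:absorb}
 0\to V\to\bigoplus_{N\in\N_i}N\otimes\Hom(N,W)\to W\to0
\end{equation}
with $V$ projective, and $\Hom(A,-)$ is exact on it for $A\in\F\cup\N_{i+1}$. Let $\V$ be the set of these kernels. Then
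\begin{equation}\label{eq:new}
 (\F\cup\N_{i+1},\ \V,\ \N_i)
\end{equation}
is an invariant strong collection which generates $\langle\E_0,\ldots,\E_{j+1}\rangle$, and $\Hom(V,N)=\Hom(N,W)^*$. We show that it satisfies (i)--(iii) for $i\gg0$.

\emph{Step 2: Growth.} Fix $W\in\E_{j+1}$. Put $h(N)=\dim\Hom(N,W)$ and let $m_i$ be the maximum of $h$ on $\N_i$. The $m_i$ are positive integers for $i\ge1$, so $m_i\geq m_{i-1}$ for some $i\geq2$. By \eqref{eq:seed}, every $Q\in\N_{i-1}$ then satisfies $h(LQ)\geq3m_i-m_{i-1}\geq2m_i$. It follows that, for all large $i$, the minimum of $h$ on $\N_{i+1}$ is at least twice its maximum on $\N_i$. In particular, all the numbers $k_{VN}=h(N)$ tend to infinity with $i$.

\emph{Step 3: The new seed.} Let $\Phi$ be either $\Phi_y$ or $\Hom(A,-)$ with $A\in\F$. By \eqref{eq:absorb}, the cokernel of $\Phi(V)\to\Phi(N)\otimes\Hom(N,W)$ has dimension at most $\dim\Phi(W)$. This is bounded independently of $i$ and $y$. So, for $i\gg0$, all these functors are rich for $(\V,\N_i)$ by Lemma \ref{lem:rich}\,a).

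Now let $\Phi=\Hom(U,-)$, where $U=LQ\in\N_{i+1}$. We check condition b). For $N\in\N_i$, the dimension of $\Phi(N)=\Hom(N,Q)^*$ is one of the arrow multiplicities of the original seed, so it is bounded. Suppose that $\Phi(N)$ is not spanned by the images of $\Phi(V)$. Then some non-zero $\varphi\in\Hom(N,Q)$ annihilates these images. Every $g:Q\to W$ induces a morphism from \eqref{eq:seed} to \eqref{eq:absorb}, hence a map $U\to V$. Its composite with $\alpha\in\Hom(V,N)=\Hom(N,W)^*$ takes the value $\alpha(g\varphi)$ on $\varphi$. Thus $g\varphi=0$ for all $g$.

Write $N=LQ'$ with $Q'\in\N_{i-2}$, and view $\varphi$ as an element of $\Hom(Q,Q')^*$. Then $g\otimes\varphi$ is a map from the middle term of the sequence \eqref{eq:seed} for $Q'$ to $W$, and it vanishes on $N$. We obtain an injection $\Hom(Q,W)\to\Hom(Q',W)$, contradicting Step 2. Hence $\Phi$ is rich, and Lemma \ref{lem:rich} gives (i) for \eqref{eq:new}.

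Property (ii) and the factorisation in (iii) follow from Step 1 and the local splitting of \eqref{eq:seed}. If $W'$ belongs to a later level and $a>0$, then $\Ext^a(V,W')\cong\Ext^{a+1}(W,W')=0$. This completes the induction.

For the last assertion, pass to $(\F,\N_2,\N_1)$, all of whose objects lie locally in $\add\N_1$. By \eqref{eq:serre} and Lemma \ref{lem:cover}, their sum covers $P\otimes\LL^\nu$ for $\nu\gg0$, and this cover splits locally.
\end{proof}

\begin{example}
Let $X$ be the blow-up of $\PP^3$ along a finite $G$-invariant set of points, with exceptional divisors $E_x$. The levels $\OO,\ldots,\OO(3),\{\OO_{E_x}\},\{\OO_{E_x}(1)\}$ satisfy the hypotheses of Theorem B. There are morphisms of degrees $0$ and $1$ from $\OO_{E_x}$ to $\OO_{E_x}(1)$, so no choice of shifts makes this collection strong. The proof above separates these two levels by a mutated seed.
\end{example}

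In practice, the two levels of the seed are not adjacent at first.

\begin{lemma}\label{lem:adjacent}
In the absolute case, let $(\E_0,\ldots,\E_t)$ be an invariant full semistrong collection of short sheaves, and let $0<b\leq t$. Suppose that
\begin{enumerate}[a)]
\item every object of $\E_0,\ldots,\E_b$ is either a torsion sheaf or a bundle with no $\Ext^1$ to any object of the collection, and $\E_0$ and $\E_b$ consist of bundles;
\item every $N\in\E_b$ is generated by $\E_0$, and $\dim\Hom(U,N)\geq\rk N+2$ for all $U\in\E_0$;
\item every bundle in $\E_1,\ldots,\E_{b-1}$ is a subsheaf of an object of $\add\E_b$;
\item every object other than the bundles in a) is covered by an object generated by the earlier levels.
\end{enumerate}
Then $X$ has a full prepared collection.
\end{lemma}

\begin{proof}
The pair $(\E_0,\E_b)$ is a seed by Lemma \ref{lem:rich}\,b). Mutate the intermediate levels to the right through $\E_b$. A bundle $B$ becomes $B'[-1]$ and a torsion sheaf $W$ becomes $W'$, where
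\[
 0\to B\to N_B\to B'\to0,\qquad 0\to N_W\to W'\to W\to0
\]
are exact and $N_B,N_W\in\add\E_b$. The sheaves $B'$ and $W'$ are short. Since mutation is an equivalence, we have $\Ext^a(B',W')=\Ext^{a-1}(B,W)$ and $\Ext^a(W',B')=\Ext^{a+1}(W,B)$, while the groups between two objects of the same kind are unchanged. So these groups vanish for $a\geq2$. The remaining vanishing conditions follow from the two sequences and a). Finally, $N_B$ covers $B'$. If $A$ covers $W$, then the fibre of the composite $A\to W\to N_W[1]$ covers $W'$.
\end{proof}

\section{Blow-ups along transversal centres}\label{sec:blowup}

\begin{definition}
A smooth projective $G$-variety is \emph{good} if it is a point, is $\PP^1$, or has a full prepared collection in the absolute sense.
\end{definition}

By Theorem \ref{thm:strong}, a good variety has an invariant full strong exceptional collection of vector bundles. Note that a collection which is prepared for some $(\pi,P)$ is prepared in the absolute sense. Moreover, if $R\pi_*\OO_X=\OO_Y$, then the pull-back of a prepared collection on $Y$ is prepared. Indeed, injective maps of bundles stay injective, and covers are characterised by the local lifting of a surjection from a free sheaf.

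\begin{lemma}\label{lem:bundles}
A product of projective spaces is good for any action. If $Y$ is good of dimension at least two and $X\to Y$ is an equivariant fibre product of projective bundles, whose classes $\OO_i(1)$ are permuted by $G$, then $X$ is good.
\end{lemma}

\begin{proof}
For a product of dimension at least two, apply Lemma \ref{lem:adjacent} to the first and last levels of the product of the Beilinson collections. For the second statement, let $\E$ be a full prepared collection on $Y$. Order the collections $\E\otimes\OO(a)$ by $\sum a_i$, where $a_i$ runs from $0$ to the dimension of the $i$th fibre, and spread them. The objects with $a\neq0$ are relatively globally generated, so they are covered by pull-backs from $Y$.
\end{proof}

\begin{proposition}\label{prop:blowup}
Let $Y$ be good and let $Z_1,\ldots,Z_t$ be smooth subvarieties of codimension $c\geq2$ which are permuted by $G$ and meet transversally. Suppose that every non-empty intersection $Z_I=\bigcap_{i\in I}Z_i$ is connected and is good for the stabiliser of $I$. Then the blow-up $\pi:X\to Y$ of all the $Z_i$ is good.
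\end{proposition}

\begin{proof}
Let $E_i$ be the exceptional divisors. For $0\leq j\leq c-1$, let $P_j$ be the sum of the line bundles $\OO(-\sum a_iE_i)$ with $0\leq a_i\leq j$, and let $\DD_j$ be the linear subcategory which it generates. \'Etale locally on $Y$, the morphism $\pi$ is a product of blow-ups of $\A^c$ at the origin and an identity map. So the complexes $H(A,B)$ below can be computed one factor at a time. In particular $H^{>0}(P_j,P_j)=0$, and $\DD_{c-1}=\DD(X)$ by \cite{Orl92}. We prove by induction on $\dim Y$ that
\begin{equation}\label{eq:claim}
 \DD_j\text{ is generated by a collection which is prepared for }(\pi,P_j).
\end{equation}

\emph{Step 1: One layer.} Fix $1\leq j\leq c-1$. For a single centre $Z$, put $F=\OO_E(-(j-1)E)$. The cohomology of $\PP^{c-1}$ shows that, for $0\leq a<j$, the complex $H(\OO(-aE),F)$ is a sheaf and
\begin{equation}\label{eq:factor}
 H(F,\OO(-aE))=0,\quad H(F,F)=\OO_Z,\quad H(F,\OO(-jE))=\OO_Z[-1].
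\end{equation}
Let $\widetilde Z_I$ be the blow-up of $Z_I$ along its intersections with the other centres. Then $E_I=\bigcap_{i\in I}E_i$ is a fibre product of projective bundles over $\widetilde Z_I$. Let $\Theta_I:\DD(\widetilde Z_I)\to\DD(X)$ be the exact functor which pulls back to $E_I$, pushes forward and twists by $\OO(-(j-1)\sum_{i\in I}E_i)$. It is fully faithful \cite{Orl92}. Let $S_I$ be the image of the bundle $P_{j-1}$ of $\widetilde Z_I$, let $\mathsf S_I$ be the linear subcategory it generates, and put $S^m=\bigoplus_{|I|=m}S_I$. By \eqref{eq:factor}, $H(S_I,S_{I'})$ is a sheaf, and it vanishes unless $I\subset I'$.

Let $B$ be a summand of $P_j$ with exponents $a_i$, and put $J=\{i:a_i=j\}$. Then $B$ has the right resolution
\[
 C^\bullet=B\Big(\sum_{i\in J}E_i\Big)\otimes\bigotimes_{i\in J}\big[\OO\to\OO_{E_i}\big],\qquad C^m\in\add S^m .
\]
Conversely, $S_I$ has a Koszul resolution in $\add P_j$. So the $\mathsf S_I$, ordered by $|I|$, form a semiorthogonal decomposition of $\DD_j$, with $\mathsf S_\varnothing=\DD_{j-1}$.

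Put $K^m=\ker(C^m\to C^{m+1})$. Let $\mathcal K^m$ be the class of sheaves which are locally summands of sums of the $K^m$, as $B$ varies. Taking $|J|=m$, we see that it contains $S^m$. By \eqref{eq:factor}, the complex $H(S_I,B)$ has cohomology only in degree $|I|$. It is represented by $H^0(S_I,C^\bullet)$, whose part in degrees at least $m$ represents $H(S_I,K^m)[-m]$. Therefore
\begin{equation}\label{eq:cech}
 H^{>0}(S_I,K^m)=0\qquad\text{for }|I|\leq m .
\end{equation}
In particular, $C^m\to K^{m+1}$ is locally a right $\add S^m$-approximation.

\emph{Step 2: Lowering the codimension.} By descending induction on $m\geq1$, we construct an invariant semistrong collection $\W^m$ in $\mathcal K^m$ which generates $\langle\mathsf S_I:|I|\geq m\rangle$. It is empty for $m>t$.

Let $|I|=m$. Applying \eqref{eq:claim} and Theorem \ref{thm:strong} to $Z_I$, we find a strong collection generating $\mathsf S_I$ and invariant under the stabiliser of $I$. Its objects lie locally in $\add S_I$, and $S_I$ lies locally in the additive closure of its last level. If $Z_I$ is a point or $\PP^1$, then it meets no other centre and we use the Beilinson collection instead. Make these choices for one $I$ in each orbit and transport them by $G$. Their union is an invariant strong collection $(\F,\N)$, where $\N$ is the union of the last levels.

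Twist $\W^{m+1}$ by a large power of $\LL$. By \eqref{eq:cech}, there is then no higher $\Ext$ from $(\F,\N)$ to any $W\in\W^{m+1}$. Moreover, the map $\bigoplus_{N\in\N}N\otimes\Hom(N,W)\to W$ is locally a right $\add S^m$-approximation. By Lemma \ref{lem:schanuel}, it is surjective and its kernel $LW$ lies in $\mathcal K^m$. Put $\W^m=(\F,L\W^{m+1},\N)$. The defining sequences give $\Ext^{\geq2}(\F,LW)=0$ and $\Ext^{>0}(LW,\N)=0$, and $L$ is fully faithful. So $\W^m$ is semistrong.

\emph{Step 3: Conclusion.} Write $\W_j$ for the collection $\W^1$ of the $j$th layer. In the sequences $0\to B\to C^0\to K^1\to0$, we have $B\in\add P_j$ and $C^0\in\add P_{j-1}$. Hence, relative to any $P_{j'}$ with $j'\geq j$, the objects of $\W_j$ are short and are covered by sums of negative twists of $P_{j-1}$. Let $\E$ be a full prepared collection on $Y$. Its pull-back is prepared for $(\pi,P_j)$, because $R\pi_*P_j^\vee$ is a free sheaf. Finally, $H^{\geq2}$ vanishes between short sheaves, and $H^{\geq1}$ vanishes from projective to short sheaves. Spreading $(\pi^*\E,\W_1,\ldots,\W_j)$ therefore proves \eqref{eq:claim}.
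\end{proof}

\section{Quotients of products of projective lines}\label{sec:quotients}

\subsection{Torus quotients}
Let $Q$ be a set with $q$ elements and put $h=\lfloor q/2\rfloor$. Let $T$ be the diagonal torus of $\SL_2$, and write $\chi^w$ for the character $z\mapsto z^{2w}$, which we say has weight $w\in\half\Z$. Let $T$ act on $\A^d\times\A^d\times(\PP^1)^Q$. The coordinates $u$ and $v$ of the affine factors have weights $1$ and $-1$, and the homogeneous coordinates $x_j$ and $y_j$ have weights $\half$ and $-\half$. For the symmetric linearisation, a point is unstable if and only if $u$ and more than $q/2$ of the $x_j$ vanish, or $v$ and more than $q/2$ of the $y_j$ vanish. Let $\YY_d(q)$ be the quotient stack of the semistable locus. Let $X_d(q)$ be the GIT quotient, blown up at its strictly semistable points if $q$ is even.

For $J\subset Q$, let $L(J,w)=\OO(J)\otimes\chi^w$, so that its invariant sections are the sections of $\OO(J)$ of weight $w$. The \emph{window} consists of the $L(J,w)$ with $2w\equiv|J|\pmod 2$ and
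\begin{equation}\label{eq:window}
 2|w|+\min(|J|,\,2h+1-|J|)\leq d+h .
\end{equation}
For $d=0$, the next lemma is due to \cite{BDM22,CT20b}, and the method is the same.

\begin{lemma}\label{lem:torus}
If $q$ is odd, then the window generates $\DD(X_d(q))$. For two of its members, $\Hom^\bullet(L(J,w),L(J',w'))$ vanishes unless $J\subset J'$. In that case it is concentrated in degree zero and consists of the sections of $\OO(J'\setminus J)$ of weight $w'-w$ on $\A^{2d}\times(\PP^1)^Q$.
\end{lemma}

\begin{proof}
Up to exchanging $(u,x)$ with $(v,y)$, an unstable stratum is attached to the fixed point at which $x_j=0$ exactly for $j\in K$, where $k=|K|>q/2$. The determinant of its conormal bundle has weight $d+k$. At this point, twice the weight of $L(J,w)$ is $2w+|J\cap K|-|J\setminus K|$. By \eqref{eq:window}, this lies between $-(d+h)$ and $d+h+2k-q$. So any two weights differ by less than $d+k$. Under this condition, restriction to the semistable locus does not change the equivariant $\Ext$ groups, by the quantization theorem \cite{Tel00}, \cite[Theorem 3.29]{HL15}. This gives the statement on morphisms.

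The category is generated by all the $L(J,w)$ with $2w\equiv|J|$. By symmetry, it suffices to generate those with $w\geq0$, which we do by induction on $w$. Suppose that $L(J,w)$ is not in the window, so that $w>0$. If $|J|\leq h$, choose a set $K$ of size $h+1$ disjoint from $J$. The Koszul complex of $v$ and $(y_j)_{j\in K}$ is exact, and it expresses $L(J,w)$ through bundles $L(J\cup I,w')$ with $w'=w-|I|/2-i<w$ and $0\leq i\leq d$. Those with $w'<0$ are in the window, since
\[
 2|w'|+q-|J\cup I|\leq 2d+q-(2w+|J|)\leq d+h .
\]
If $|J|>h$, choose $K\subset J$ and use $u$ and $(x_j)_{j\in K}$. The other terms are now the $L(J\setminus I,w')$, and $2|w'|+|J\setminus I|\leq d+h$ when $w'<0$, by the same computation.
\end{proof}

\subsection{Strictly semistable points}
Let $\YY(p)$ be the stack of semistable points of $(\PP^1)^p$ modulo $\SL_2$, for equal weights. Let $M(p)$ be its GIT quotient, blown up at the strictly semistable points if $p$ is even.

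In this subsection, $\YY$ is either $\YY(2r)$ with $r\geq2$, or $\YY_d(2h)$ with $d+h\geq2$. We put $m=r-2$ and $m=d+h-1$ respectively. Let $Y$ be the GIT quotient and $\widetilde Y$ its blow-up. Let $f:Y^+\to Y$ be the forgetful map from the quotient with one more point $\star$. Theorem \ref{thm:CT} or Lemma \ref{lem:torus} gives a set of generators of $\DD(Y^+)$ of the form $\F^0\cup(\F^1\otimes\OO(\star))$, where $\F^0$ and $\F^1$ are sets of bundles on $\YY$. For the torus, $\F^0$ is the window \eqref{eq:window}.

Each strictly semistable point of $Y$ has a neighbourhood, which we call a \emph{chart}, over which $\YY$ and $Y^+$ agree with $\YY_{m+1}(0)$ and $X_{m+1}(1)$. For the torus, use the standard coordinates at the fixed point. For $\YY(2r)$, the point corresponds to a partition $R\sqcup R^c$ into halves. Put one point of $R$ at $0$ and one point of $R^c$ at $\infty$, and let $u$ and $v$ be the coordinates of the other points of $R$ and $R^c$, centred at $0$ and $\infty$.

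On a chart, the members of $\F^0$ and $\F^1$ are sums of characters $\chi^w$ with $2|w|\leq m+1$. Indeed, $2|w|$ is at most $l+\min(|E|,2r-|E|)$ for $V_l(E)$, and at most $2|w_0|+\min(|J|,2h-|J|)$ for $L(J,w_0)$.

Let $(\F,U)$ be $(\F^0,\OO)$ or, in the case of $\YY(2r)$, possibly $(\F^1,V_1)$. Every $w$ with $2|w|\leq m+1$ and the parity of $U$ occurs in $\F$ on every chart, as one sees from the members with $E$ or $J$ empty, or with $|E|=2r$. The following lemma is a variant of constructions in \cite{CT20b,CT20c,SVdB23}, with the torsion objects chosen so that $\Ext^{\geq2}$ vanishes.

\begin{lemma}\label{lem:kirwan}
There is a sheaf of algebras $\Lambda$ on $\widetilde Y$ and an additive functor $F\mapsto\widetilde F$, local on $Y$, from bundles lying locally in $\add\F$ to locally projective $\Lambda$-modules. It equals $\sHom(U,-)$ over the stable locus, and $\Lambda=\widetilde U$, which is $\OO$ if $U=\OO$. There is also an invariant semistrong collection $\K$ of $\Lambda$-modules supported on the exceptional divisors, such that
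\begin{enumerate}[a)]
\item $\Hom^\bullet_\Lambda(\widetilde F,\widetilde F')=\Hom^\bullet_{Y^+}(F,F')$ for $F,F'\in\F$;
\item every $K\in\K$ has local projective dimension one, and $\Hom^\bullet(K,\widetilde F)=0=\Ext^{>0}(\widetilde F,K)$;
\item $\widetilde\F\cup\K$ generates the derived category of $\Lambda$.
\end{enumerate}
If $U=\OO$, then every $K\in\K$ is a globally generated line bundle on an exceptional divisor.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:torus} for $X_{m+1}(1)$, the complex $Rf_*\sHom(F,F')$ is the sheaf of invariant homomorphisms on $\YY$, and $Rf_*\sHom(\F^1\otimes\OO(\star),\F^0)=0$. So the two components of $\DD(Y^+)$ are stable under twists from $Y$. Let $\Gamma$ be the sheaf of invariant endomorphisms of $\bigoplus\F$ on $Y$. It follows that all twists of $\Gamma$ lie in $\langle\Gamma\rangle$, and hence
\begin{equation}\label{eq:complete}
 \text{a complex of $\Gamma$-modules with zero hypercohomology is acyclic.}
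\end{equation}
If $m=0$, then $\widetilde Y=Y$ and all weights of $\F$ occur in $U$. We take for $\widetilde F$ the sheaf of invariant maps $U\to F$, and $\K=\varnothing$. So assume that $m\geq1$.

Over a chart, $\widetilde Y$ is the total space of $\OO(-1,-1)$ on $\PP^m\times\PP^m$. Let $I(w,\nu)$ be the sheaf of semi-invariants of weight $w$ which are regular off the exceptional divisor and have order at least $\nu$ along it, where order is measured by the degree in $u$ and $v$. This is the line bundle $\OO(c,c')$, where $c-c'=w$ and $c+c'$ is the least integer $\geq\nu$ with the parity of $w$. Its sections are spanned by the monomials of weight $w$ and degree at least $\nu$.

Let $\sigma$ run through the weights of $U$. Put $\kappa=2$ if $U=\OO$ and $\kappa=1$ otherwise. For $n\in\kappa\Z$, define
\[
 T(w,n)=\bigoplus_\sigma I(w-\sigma,\ |w|+n-|\sigma|),\qquad \widetilde{\chi^w}=T(w,0).
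\]
A monomial of weight $w'-w$ has degree at least $|w'|-|w|$, so this defines a functor, independently of the splitting into characters. For exactly one $\sigma$, the two arguments of $I$ have the same parity. For that $\sigma$, we have $T(w,n)=\widetilde{\chi^\sigma}\otimes\OO(a,b)$ with $a-b=w-\sigma$ and $a+b=|w|+n-|\sigma|$. Thus $T(w,n)$ is locally projective over $\Lambda=\widetilde U$, and
\begin{equation}\label{eq:homT}
 \sHom_\Lambda(T(w,n),T(w',n'))=I(w'-w,\ |w'|-|w|+n'-n).
\end{equation}
Let $\mathcal T$ be the set of $T(w,n)$ with $2|w|\leq m+1$ and $0\leq n\leq2m+1$, where we require $n\leq m$ if $2|w|=m+1$.

There is no higher $\Ext$ within $\mathcal T$. Indeed, write \eqref{eq:homT} as $\OO(c,c')$. Its cohomology is $\bigoplus_{i\geq0}H^\bullet(\PP^m\times\PP^m,\OO(c+i,c'+i))$. As $|c-c'|\leq m+1$, higher cohomology requires either $\max(c,c')\leq-m-1$, or $|c-c'|=m+1$ and $\max(c,c')\leq0$. But
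\[
 2\max(c,c')\geq|w'-w|+|w'|-|w|+n'-n .
\]
The right side is always at least $-2m-1$, and it is at least $1$ if $|w'-w|=m+1$. Taking $n=n'=0$ gives a).

The set $\mathcal T$ generates over the chart. Fix $\sigma$, and let $[-A,B]$ be the range of $w-\sigma$, so that $A+B$ is $m$ or $m+1$. Then $\mathcal T$ contains $\widetilde{\chi^\sigma}\otimes\OO(a,b)$ whenever $0\leq\min(a,b)\leq m$ and $-A\leq a-b\leq B$, with one restriction: if $A+B=m+1$, we ask that $\max(a,b)\leq m$ on the two extreme diagonals. This region contains $m+1$ consecutive points of each row $A\leq b\leq m$ and of each column $B\leq a\leq m$. By the Koszul complexes, these rows and columns are generated. The other points of $[0,m]^2$ lie in the region, so the whole square is generated, as required.

For $T(w,n)\in\mathcal T$ with $n>0$, put $K(w,n)=T(w,n-\kappa)/T(w,n)$, and let $\K$ be the set of these modules for all charts. It is symmetric under $w\mapsto-w$, hence invariant. By \eqref{eq:homT}, for $T(w',n')\in\mathcal T$ the space $\Hom^\bullet(K(w,n),T(w',n'))$ is concentrated in degree one. It is spanned by the monomials of weight $w'-w$ whose degree lies in $[\nu,\nu+\kappa)$, where $\nu=|w'|-|w|+n'-n$. There are none if $n'<n$, or if $n'=n$, $|w'|\leq|w|$ and $w'\neq w$. There is exactly one if $(w',n')=(w,n)$. So $\K$ is an exceptional collection, ordered by $n$ and then by $|w|$. The vanishing within $\mathcal T$ shows that it is semistrong and satisfies b).

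Finally, suppose that a complex is right orthogonal to $\widetilde\F\cup\K$. By \eqref{eq:complete}, it is right orthogonal to $\widetilde\F$ locally on $Y$. It therefore vanishes over the stable locus, and is right orthogonal to $\mathcal T$ over every chart. So it is zero, which proves c).
\end{proof}

For an odd number of points we put $\widetilde F=F$ and $\K=\varnothing$. Note that a surjection of bundles on $\YY$ splits locally on $Y$, so it stays surjective under $F\mapsto\widetilde F$.

\begin{proposition}\label{prop:base}
The variety $M(p)$ is good for $S_p$, and $X_0(q)$ is good for $S_2\times S_q$, where $S_2$ exchanges $x$ and $y$.
\end{proposition}

\begin{proof}
We may assume that $p\geq5$ and $q\geq3$. Lemmas \ref{lem:torus} and \ref{lem:kirwan} and Theorem \ref{thm:CT} give a full collection consisting of a strong collection of bundles followed by $\K$. We apply Lemma \ref{lem:adjacent} to the first and last levels of bundles. Only conditions b) and c) need to be checked.

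For $M(p)$, put $r=\lfloor p/2\rfloor$. The bundles come from the $V_l(E)$ with $l+\min(|E|,2r+1-|E|)\leq r-1$ and $l+|E|$ even. If $p$ is odd, then dualising exchanges the two parities of $l+|E|$, up to an overall twist by $\OO(1,\ldots,1)$. In this case we use the parity of $r-1$. The first level then consists of bundles $V_l$ with $l\leq r-1$, and the last of bundles $N_{l'}=V_{l'}(1,\ldots,1)$ with $l'\leq r-2$.

The points of a semistable configuration can be matched into pairs of distinct points, with one left over if $p$ is odd. Multiplying by the determinants of these pairs shows that $N_{l'}$ is generated by $V_{l'}$ if $p$ is even, and by $V_{l'+1}$ if $p$ is odd. The dimension of $\Hom(V_l,N_{l'})$ is at least the multiplicity of $V_{l+l'}$ in $V_1^{\otimes p}$. This is the dimension of an irreducible $S_p$-module whose diagram has two rows, so it is at least $p-1\geq\rk N_{l'}+2$. This proves b).

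For c), let $E^c$ be the complement of $E$. If $l+2r+1-|E|\leq r-1$, then multiplication by linear forms embeds $V_l(E)$ in $N_{l+|E^c|}$. Otherwise $|E^c|>l$. Contract with the linear forms of $l$ points of $E^c$ and match the remaining points in pairs. This gives maps to $N_0$ or $N_1$, according to parity. They are jointly injective where all points are distinct, since the products of $l$ out of $l+1$ distinct linear forms span $V_l$.

For $X_0(q)$, the first level consists of bundles $L(\varnothing,w)$ and the last of bundles $L(Q,w')$. We have $|w'-w|\leq q/2-1$, so the space of maps between them has dimension $\binom q{q/2+w'-w}\geq3$. At a semistable point, $\OO(Q)$ has a non-vanishing monomial section of weight $0$ if $q$ is even, and of each weight $\pm\half$ if $q$ is odd. This gives b). Every $L(J,w)$ in the window has a non-zero map to $L(Q,w')$, where $w'$ is closest to zero subject to $|w'-w|\leq|Q\setminus J|/2$ and the parity condition. This bundle is in the window, which gives c).
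\end{proof}

\subsection{An even number of heavy points}\label{sec:even}
Let $p=2r$, $q\geq1$ and $s=\lceil q/2\rceil-1$, and let $\varepsilon>0$ be small. For $-1\leq j\leq s$, let $H_j$ be the Hassett space with $p$ \emph{heavy} markings of weight $(1-j\varepsilon)/r$ and a set $Q$ of \emph{light} markings of weight $\varepsilon$. For $p=2$, we have $H_s=X_0(q)$ by (H3). For $p\geq4$ and $j\geq0$, let $H_j'$ be the blow-up of $H_j$ along the loci $\Delta_R$, where $R$ runs through the sets of $r$ heavy markings. The locus $\Delta_R$ meets $\Delta_{R^c}$ transversally and is disjoint from the others.

\begin{proposition}\label{prop:even}
For $p\geq4$, the variety $X=H_s'$ is good for $S_p\times S_q$.
\end{proposition}

\begin{proof}
\emph{Step 1: Local structure.} Put $M=M(p)$ and $m=r-2$. By (H3), $H_s$ is a $(\PP^1)^Q$-bundle over the stable locus of $\YY(p)$. Over the chart of $R\sqcup R^c$ it agrees with $X_{m+1}(q)$, where $\Delta_R$ and $\Delta_{R^c}$ are the strict transforms of $u=0$ and $v=0$. Restricting $u$ and $v$ to given lines defines a subvariety isomorphic to $X_1(q)$, and the blow-up separates these subvarieties. So over the chart, $X$ is a locally trivial $X_1(q)$-bundle on $\PP^m\times\PP^m$. For even $q$, near the exceptional divisors of $X_{m+1}(q)$, this is the usual resolution of a linear projection on each of their two factors.

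Write $\alpha$ and $\beta$ for the affine coordinates of $X_1(q)$. The function $\alpha\beta$ is the fibre coordinate of $M$ over its exceptional divisor $\delta=\PP^m\times\PP^m$, which is a point if $p=4$. We obtain an equivariant morphism $\pi:X\to M$, which near $\delta$ is a flat base change of $\alpha\beta:X_1(q)\to\A^1$.

\emph{Step 2: The fibre.} Consider the window for $d=1$. It contains all $L(J,w)$ with $|w|\leq\half$. For a member with $w\geq1$, let $C(J,w)$ be the cokernel of $\beta:\widetilde L(J,w)\to\widetilde L(J,w-1)$. For $w\leq-1$, define it symmetrically using $\alpha$. By Lemmas \ref{lem:torus} and \ref{lem:kirwan}, for $w\geq1$ the space $\Hom^\bullet(C(J,w),\widetilde L(J,w'))$ is the part of $\C[\alpha]$ of weight $w'-w$, placed in degree one. So $C(J,w)$ is exceptional, and it is left orthogonal to the other $\widetilde L(J,w')$ with $|w'|\leq|w|$. Hence $\DD(X_1(q))$ has the following semiorthogonal generating sequence. For increasing $|J|$, take the bundles $\widetilde L(J,w)$ with $|w|\leq\half$ together, and then the $C(J,w)$ by increasing $|w|$. At the end, take $\K$.

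\emph{Step 3: A collection on $X$.} The sheaves of Step 2 extend over the chart. The $\widetilde L(J,w)$ are pulled back from $H_s$. The sheaf $C(J,w)$ is the cokernel of the map given by all the coordinates $v$, or all the coordinates $u$. The members of $\K$ are pulled back from line bundles on the exceptional divisors of $H_s$. In particular, the group permutes these torsion sheaves. Each such sheaf $C$ satisfies $H(C,C)=\OO_\delta$. So the sheaves $C\otimes\OO(a,b)$ with $0\leq a,b\leq m$ form a strong collection generating a linear subcategory.

Let $B_J$ be the bundle on $X$ induced by $\OO(J)$ if $|J|$ is even, and by $V_1\otimes\OO(J)$ if $|J|$ is odd. Over a chart, it is the sum of the $\widetilde L(J,w)$ with $|w|\leq\half$. Thus $H(B_J,B_J)$ is the algebra $\Lambda$ of Lemma \ref{lem:kirwan} for $\YY(p)$, with $U=\OO$ or $U=V_1$ respectively. In the second case, both algebras are locally generated by two idempotents, $\alpha$ and $\beta$. The functor $-\otimes^L_\Lambda B_J$ is therefore fully faithful. It sends $\widetilde\F\cup\K$ to a semistrong collection of sheaves, each with a local resolution of length at most one in $\add B_J$.

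Order all these collections as in Step 2 and spread them. They generate linear subcategories which together generate locally on $M$, so the resulting collection is full. The bundles $\widetilde L(J,w)$ have no higher relative $\Ext$ to any of its objects. It follows from the resolutions of length one, and from Lemma \ref{lem:kirwan}, that the collection is semistrong and that its bundles have no $\Ext^1$ to any of its objects.

\emph{Step 4: Covers.} We show that every object outside the first component $\pi^*\DD(M)$ is covered by the earlier components. This can be checked locally on $M$. Indeed, the cone of the right projection to a linear admissible subcategory is also locally right orthogonal to it, so local maps from the subcategory lift to the projection.

The sheaf $C(J,w)$ is a quotient of an earlier line bundle, and the members of $\K$ are globally generated. It remains to treat $L(J,w)$ with $J\neq\varnothing$ and $|w|\leq\half$. It is generated by the two bundles $L(J\setminus j,w\pm\half)$, for any $j\in J$. These are in the window unless $|J|$ is odd and greater than $q/2$. In that case, $L(J,\half)$ is generated by the $L(J\setminus j,0)$ through the maps $x_j$ and $\alpha y_j$ with $j\in J$, which have no common semistable zero. The case $w=-\half$ is symmetric.

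\emph{Step 5: The seed.} If $p\geq6$, use the pull-back of a full prepared collection on $M$ for the first component. After spreading, the whole collection is prepared.

If $p=4$, then $M=\PP^1$, the first level is $\{\OO\}$, and every object is a bundle or a torsion sheaf. Apply Lemma \ref{lem:adjacent}, taking for $\E_b$ the first level of the component of $B_Q$. At every semistable point, $\OO(Q)$ has a non-vanishing monomial section of each admissible weight $w$ with $|w|\leq\half$. So $B_Q$ is relatively globally generated. Moreover, $\OO(J)$ embeds in $\OO(Q)$ on a general fibre. Conditions b) and c) therefore hold once this component is twisted far enough.
\end{proof}

\section{Invariant collections on Hassett spaces}\label{sec:hassett}

Divide the markings into \emph{colours}, in such a way that markings of the same colour have the same weight. Let $G\subset S_n$ be the group of permutations preserving each colour. Theorem A is the case of a single colour in the following result.

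\begin{theorem}\label{thm:hassett}
If some colour has weight one, then $\M_\ba$ is good for $G$. In particular, it has a $G$-invariant full strong exceptional collection of vector bundles.
\end{theorem}

\begin{proof}
We use induction on $n$, and may assume that $n\geq5$.

\emph{Step 1: Wall-crossing.} Suppose that $\bb\leq\ba$ is an invariant weight for which $\M_\bb$ is good. We claim that $\M_\ba$ is good. Decreasing all weights slightly does not change a Hassett space. So we may join $\bb$ to $\ba$ by an increasing segment of invariant weights which meets one wall at a time. On a wall, the sets $S$ of weight one have prescribed numbers of markings of each colour. By (H1) and (H2), crossing the wall blows up transversal centres $\Delta_S$ of the same codimension. Their non-empty intersections are Hassett spaces with fewer markings, in which the merged points form a new colour of weight one. These are good by induction, and the claim follows from Proposition \ref{prop:blowup}.

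\emph{Step 2: The starting point.} Choose a colour of weight one and call its $p$ markings heavy. Put $q=n-p$.
\begin{itemize}
\item If $p=1$, scale the other weights until their sum is slightly greater than $1$. Then $\M_\bb=\PP^{n-3}$ \cite[Section 6]{Has03}.
\item If $q=0$ or if $p\geq3$ is odd, give the heavy markings a weight slightly greater than $2/p$, and the others a very small weight. By (H3), $\M_\bb$ is the $q$th fibre power of a $\PP^1$-bundle over $M(p)$. It is good by Proposition \ref{prop:base} and Lemma \ref{lem:bundles}.
\item If $p=2$, take $\M_\bb=X_0(q)$, which is good by Proposition \ref{prop:base}.
\item If $p=2r\geq4$ and $q\geq1$, take $\M_\bb=H_{-1}$, in the notation of Section \ref{sec:even}. By (H2), this is $H_0'$.
\end{itemize}

\emph{Step 3: The last case.} We show by descending induction on $j$ that $H_j'$ is good, starting from Proposition \ref{prop:even}. For $1\leq j\leq s$, the space $H_{j-1}$ is the blow-up of $H_j$ along the $\Delta_{R\cup J}$ with $|J|=j$. Each of these centres is contained in a given $\Delta_{R'}$, transversal to it, or disjoint from it. So the ideal of $\Delta_{R'}$ pulls back to the ideal of its strict transform, up to an invertible factor. Hence $H_{j-1}'$ is the blow-up of $H_j$ in the product of the ideals of all the $\Delta_{R\cup J}$ and $\Delta_{R'}$. Equivalently, it is the blow-up of $H_j'$ along the preimages $Z_{R,J}$ of the $\Delta_{R\cup J}$.

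By (H1), $Z_{R,J}$ is smooth of codimension $j+1$. It is a $\PP^{r-2}$-bundle over the blow-up of $\Delta_{R\cup J}$ along $\Delta_{R\cup J}\cap\Delta_{R^c}$. These last two varieties are Hassett spaces with fewer than $n$ markings, one of which is distinguished and has weight one. The first has dimension $r+q-j-2\geq2$. So $Z_{R,J}$ is good by induction, Proposition \ref{prop:blowup} and Lemma \ref{lem:bundles}.

The only other non-empty intersections of the centres are the $Z_{R,J}\cap Z_{R^c,J'}$ with $J\cap J'=\varnothing$. By (H1), such an intersection is transversal, and it is the product of $\PP^{r-2}\times\PP^{r-2}$ with a smaller Hassett space having two markings of weight one. It is good by induction and Lemma \ref{lem:bundles}. Proposition \ref{prop:blowup} now shows that $H_{j-1}'$ is good.

Thus $\M_\ba$ is good, and Theorem \ref{thm:strong} gives the required collection.
\end{proof}

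\end{document}
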